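\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ld}{\ell\delta}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}
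\newcommand{\End}{\operatorname{End}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\begin{document}

\title{Strongly minimal differential equations on isotrivial algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that every strongly minimal equation $y^{(n)}=f(y,\dots,y^{(n-1)})$ of order $n\geq3$, with $f$ rational over an arbitrary differential field of characteristic zero, is geometrically trivial. In order two all exceptions come from Picard's equation. The proof studies the action of the Kodaira--Spencer class on two-forms. We also determine the orders of Manin kernels over $\CC(t)$ and over fields of classical functions. Over these fields every strongly minimal set of odd prime order is geometrically trivial. This answers questions of Dupuy and Freitag.
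\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The finite rank part of a differentially closed field is assembled from minimal types and strongly minimal sets. The trichotomy of Hrushovski and Sokolovi\'c \cite{HS} sorts these into three kinds: those nonorthogonal to the constants, those nonorthogonal to a Manin kernel, and the geometrically trivial ones. For an equation of the third kind, any algebraic dependence among generic solutions and their derivatives is already visible in a pair of solutions. An \emph{autonomous} strongly minimal equation of order at least two is always of the third kind. This is a key step in many applications, including:
\begin{itemize}
\item the study of the $j$-function by Freitag and Scanlon \cite{FS},
\item the Ax--Lindemann--Weierstrass theorem for Fuchsian groups of Casale, Freitag and Nagloo \cite{CFN},
\item Jaoui's theorem on generic vector fields \cite{Jaoui},
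\item the classification of relations between solutions of Poizat equations \cite{FJMN}.
\end{itemize}

For nonautonomous equations, Manin kernels have had to be excluded case by case. Nagloo and Pillay \cite{NP} did this for Painlev\'e equations with generic parameters. Nagloo \cite{Nagloo} and Eagles and Nagloo \cite{EN} did it for the second Painlev\'e family. Dupuy and Freitag \cite[\S1.1]{DF} proposed a general route: find restrictions on the orders of Manin kernels. They point out that if order three could be excluded, then strong minimality would imply triviality in that order. They also announce, with Scanlon, that every order $n\geq2$ occurs over a differentially closed field. Any restriction must therefore come from the shape of the equation or from its field of coefficients. We prove restrictions of both kinds.

\subsection{Differential equations, differential forms, and geometric triviality.}
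Hrushovski and Itai \cite{HI}, and then Rosen \cite{Rosen} and Dupuy and Freitag \cite{DF}, studied order one equations through one-forms on curves. In higher order, triviality turns out to be governed by two-forms. Let $X$ be a strongly minimal set of order $n\geq3$ living on a smooth projective variety $V$. Our main result, Theorem~\ref{T:main}, says that $X$ is geometrically trivial whenever cup product with the Kodaira--Spencer class
\[
H^0(V,\Omega^2_V)\longrightarrow H^1(V,\Omega^1_V)
\]
is zero. This condition involves only the variety, and not the equation on it. It holds if $V$ is defined over the constants, if $V$ is rationally connected, and if $V$ is a complete intersection. In particular:
\begin{quote}
\emph{Over any differential field of characteristic zero, every strongly minimal system $y_i'=f_i(y_1,\dots,y_n)$, $1\leq i\leq n$, with $f_i$ rational and $n\geq3$, is geometrically trivial.}
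\end{quote}
For $n=2$ the only exceptions are the finite covers of Picard's case of the sixth Painlev\'e equation. There are no exceptions among strongly minimal polynomial systems (Theorem~\ref{T:hypersurfaces}).

The proof uses local modularity to map $V$ onto the quotient of a simple nonisotrivial abelian variety by a finite group. We then show that, unless the abelian variety is an elliptic curve, some two-form with nonzero Kodaira--Spencer derivative descends to the quotient. Related questions on the birational geometry of such quotients were studied by Koll\'ar and Larsen \cite{KL}. Theorem~\ref{T:hypersurfaces} builds on an idea of Nishioka \cite{Nishioka} and Nagloo \cite{Nagloo}, who showed for the first two Painlev\'e equations that algebraic relations can only ramify along invariant curves.

\subsection{The orders of Manin kernels.}
Let $K$ be the algebraic closure of $\CC(t)$. More generally, one may enlarge $K$ by repeatedly solving linear equations, composing with abelian functions, and adjoining generic solutions of strongly minimal polynomial systems. Theorem~\ref{T:orders} says that a simple nonisotrivial abelian variety of dimension $g$ over $K$ with Manin kernel of order $n$ exists if and only if
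\[
n=2g,\qquad\text{or}\qquad g<n<2g\ \text{ and }\ \gcd(g,n)>1 .
\]
So the orders which occur are exactly $2$ and the composite numbers, and \emph{every strongly minimal set of odd prime order over $K$ is geometrically trivial}, whatever variety it lives on. The hypothesis on $K$ is needed: every order occurs once we adjoin to $\CC(t)$ a solution of one suitable first order equation (Theorem~\ref{T:hilbert}).

The closest earlier results here are the example with $(g,n)=(4,6)$ in Bertrand and Pillay \cite{BP} and Andr\'e's study \cite{Andre} of the module generated by the invariant differentials under the Gauss--Manin connection. Like Andr\'e, we rely on Deligne's semisimplicity theorems. We also answer the two questions of \cite[\S6.5]{DF} on the Kodaira--Spencer stratification (Proposition~\ref{P:jacobians}). One formula in \cite{DF} needs a correction, given in Remark~\ref{R:correction}; none of our proofs use that formula.

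\section{Generalities and background}

\subsection{Types and the varieties they live on}
We work in a saturated differentially closed field of characteristic zero with derivation $\delta$. The letter $K$ denotes an algebraically closed differential subfield. An abelian variety is \emph{nonisotrivial} if it does not descend to the constants.

The \emph{order} of $p=\tp(a/K)$ is the transcendence degree of $K\langle a\rangle$ over $K$. When it is finite, $K\langle a\rangle$ is the function field of a variety $V$, and we say that $p$ \emph{lives on} $V$. The type is \emph{minimal} if it is nonalgebraic and all its forking extensions are algebraic. We state our results for minimal types. They apply to a strongly minimal set through its generic type.

To \emph{extend the base} is to replace $K$ by a larger algebraically closed differential field, and $p$ by its nonforking extension. This preserves the order, minimality and geometric triviality, and replaces $V$ by its base change.

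\begin{definition}\label{D:invariant}
Let $V$ be a smooth $K$-variety and let $\delta$ be a derivation of $K(V)$ extending that of $K$. Let $Z\subset V$ be an irreducible hypersurface and $x$ a uniformizer of $\OO_{V,Z}$. Let $m\geq0$ be least such that $x^m\delta$ preserves $\OO_{V,Z}$. We call $Z$ \emph{invariant} if $x^m\delta(x)\in x\OO_{V,Z}$.
\end{definition}

Thus $Z$ is not invariant exactly when the solution curves cross it.

\subsection{Review of Kodaira--Spencer classes}\label{S:KS}
A smooth projective $K$-variety $V$ has a Kodaira--Spencer class $\KS_V(\delta)\in H^1(V,T_V)$, which vanishes if $V$ is defined over the constants. Cup product and contraction give maps
\[
\kappa_V\colon H^0(V,\Omega^i_V)\longrightarrow H^1(V,\Omega^{i-1}_V).
\]
They are induced by the Gauss--Manin connection $\nabla_\delta$ on $H^i_{\dR}(V/K)$ \cite[\S1.4]{Katz}. Hence they commute with pullback and with extension of the base. Recall also that pullback by a surjective morphism of smooth projective varieties is injective on each $H^q(\Omega^i)$.

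For an abelian variety $A$, put $\Omega_A=H^0(A,\Omega^1)\subset H^1_{\dR}(A/K)$, and write
$\theta_A\colon\Omega_A\to H^1(A,\OO)$ for $\kappa_A$ in degree one. Its rank is the \emph{Kodaira--Spencer rank} of $A$. The map $\theta_A$ determines $\KS_A(\delta)$, so it is zero exactly when $A$ descends to the constants \cite[Ch.~3]{Buium94}. On $H^0(A,\Omega^2)=\bigwedge^2\Omega_A$ we have, up to sign,
\begin{equation}\label{E:leibniz}
\kappa_A(\omega\wedge\omega')=\theta_A(\omega)\otimes\omega'-\theta_A(\omega')\otimes\omega\ \in\ H^1(A,\OO)\otimes\Omega_A .
\end{equation}

\subsection{Manin kernels}
The Manin kernel $A^\sharp$ is the Kolchin closure of the torsion of $A$. It is connected and divisible, and it is the smallest Zariski dense definable subgroup of $A$. Isogenies map Manin kernels onto Manin kernels.

Let $U(A)$ be the largest $\nabla_\delta$-stable subspace of $H^1_{\dR}(A/K)$ contained in $\Omega_A$. It is the limit of the chain $U_0=\Omega_A$, $U_{k+1}=\{\omega\in U_k:\nabla_\delta\omega\in U_k\}$. So it is defined over any differential field of definition of $A$, and it commutes with products and field extensions.

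\begin{fact}[{\cite{Buium92}, \cite{Marker}, \cite[\S3]{BP}}]\label{F:dgroup}
Let $\dim A=g$. There is an extension $G$ of $A$ by a vector group $G_0$, with $\dim G=2g-\dim U(A)$, and a $D$-group structure on $G$ such that the kernel of the logarithmic derivative $\ld\colon G\to\Lie G$ projects bijectively onto $A^\sharp$. In particular
\begin{equation}\label{E:order}
\ord A^\sharp=2g-\dim U(A).
\end{equation}
\end{fact}

Here $G$ is the universal vector extension of $A$ modulo the largest $D$-subgroup of its vector part. The $D$-group structure is a regular homomorphic section $s$ of the first jet space, and the homomorphism $\ld$ sends $y$ to $\delta y-s(y)$, translated to the origin. If $A$ is nonisotrivial then $U(A)\neq\Omega_A$, so $g<\ord A^\sharp\leq2g$.

\subsection{Model theory and differential equations}

\begin{fact}[\cite{HS}]\label{F:trichotomy}
Let $p$ be a minimal type over $K$ of order $n\geq2$ which is not geometrically trivial. Then $p$ is nonorthogonal to $A^\sharp$ for a simple nonisotrivial abelian variety $A$ over $K$, and $n=\ord A^\sharp$. The Manin kernel of any simple nonisotrivial abelian variety is strongly minimal, locally modular and not geometrically trivial.
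\end{fact}

See \cite[\S2.1]{NP} for a published guide to the proof, and \cite{LSM} for the fact that $A$ can be taken over $K$. We also use the following consequence of local modularity.

\begin{fact}[\cite{HP}]\label{F:cosets}
Let $A$ be simple and nonisotrivial over $K$. Every complete type over $K$ in $(A^\sharp)^r$ is the generic type of a $K$-definable coset of a connected definable subgroup.
\end{fact}

\section{Nontrivial types and quotients of abelian varieties}

\subsection{Finite quotients of Manin kernels}

\begin{proposition}\label{P:quotient}
Let $p=\tp(a/K)$ be minimal of order $n\geq2$ and not geometrically trivial. After extending the base, there exist
\begin{enumerate}
\item a simple nonisotrivial abelian variety $B$ over $K$ with $\dim B<n\leq2\dim B$,
\item a finite Galois extension $M$ of $K\langle a\rangle$, with group $\Gamma$,
\item a point $b\in B(M)$, generic over $K$ in a $K$-definable coset of $B^\sharp$,
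\end{enumerate}
such that for each $\sigma\in\Gamma$ we have $\sigma(b)=\alpha_\sigma(b)$ for an automorphism $\alpha_\sigma$ of the $K$-variety $B$.
\end{proposition}

\begin{proof}
By Fact~\ref{F:trichotomy}, after extending the base, $a$ is interalgebraic over $K$ with a generic point $c$ of some $A^\sharp$. Let $M$ be a finite Galois extension of $K\langle a\rangle$ containing $c$. Its Galois group $\Gamma$ commutes with $\delta$, so the tuple $\bar c=(\sigma c)_{\sigma\in\Gamma}$ lies in $(A^\sharp)^\Gamma$. This tuple has Lascar rank one over $K$. By Fact~\ref{F:cosets} it is generic in a coset of a connected definable subgroup $H$ of rank one.

The Zariski closure $B$ of $H$ is an abelian subvariety of $A^\Gamma$, so it is isogenous to some $A^k$. Then $B^\sharp$ has rank $k$ and is contained in $H$. Hence $k=1$ and $H=B^\sharp$. The algebraic locus $P$ of $\bar c$ over $K$ is a translate of $B$.

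Each $\sigma\in\Gamma$ permutes the coordinates of $\bar c$. Since $\sigma(\bar c)$ has the same locus as $\bar c$, this permutation restricts to an automorphism of $P$. Choose $c_0\in P(K)$, identify $P$ with $B$ by subtracting $c_0$, and put $b=\bar c-c_0$.
\end{proof}

Each $\alpha_\sigma$ is a group automorphism followed by a translation. These linear parts form a finite subgroup $\Gamma_0\subset\Aut(B)$. Translations act trivially on $H^0(B,\Omega^i)$.

\begin{lemma}\label{L:descend}
In this situation, let $V$ be a smooth projective model of $K\langle a\rangle$. If $\eta\in H^0(B,\Omega^i)$ is $\Gamma_0$-invariant and $\kappa_B(\eta)\neq0$, then $\kappa_V$ is nonzero on $H^0(V,\Omega^i)$.
\end{lemma}

\begin{proof}
Choose a smooth projective model $V'$ of $M$ with morphisms $\pi\colon V'\to V$ and $f\colon V'\to B$, the latter given by $b$. The map $f$ is surjective because $B^\sharp$ is Zariski dense. The form $f^*\eta$ is fixed by $\Gamma$, so it equals $\pi^*\eta_0$ for a rational form $\eta_0$ on $V$. The form $\eta_0$ is regular, since $|\Gamma|\,\eta_0$ is the trace of the regular form $f^*\eta$. Finally
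\[
\pi^*\kappa_V(\eta_0)=\kappa_{V'}(f^*\eta)=f^*\kappa_B(\eta)\neq0 . \qedhere
\]
\end{proof}

\subsection{Invariant two-forms}

\begin{lemma}\label{L:twoform}
Let $B$ be a simple nonisotrivial abelian variety of dimension $g\geq2$, and let $\Gamma_0\subset\Aut(B)$ be finite. Then there is a $\Gamma_0$-invariant $\eta\in H^0(B,\Omega^2)$ with $\kappa_B(\eta)\neq0$.
\end{lemma}

\begin{proof}
The map $\theta=\theta_B$ is nonzero and $\Gamma_0$-equivariant. Choose an irreducible subrepresentation $X\subset\Omega_B$ on which $\theta$ is nonzero, and hence injective. A $\Gamma_0$-invariant polarization identifies $H^1(B,\OO)$ with the dual of $\Omega_B$. Therefore $\Omega_B$ contains a subrepresentation $X'$ isomorphic to the dual of $X$.

Suppose that we can choose $X'\neq X$. Take dual bases $x_i$ of $X$ and $x_i'$ of $X'$, and put $\eta=\sum x_i\wedge x_i'$. This form is invariant. The $x_i$ and $x_i'$ together are linearly independent and $\theta(x_1)\neq0$, so $\kappa_B(\eta)\neq0$ by \eqref{E:leibniz}.

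Otherwise $X$ is self-dual and has multiplicity one in $\Omega_B$. If the invariant bilinear form on $X$ is alternating, it gives a nonzero invariant $\eta\in\bigwedge^2X$. Then $\kappa_B(\eta)\neq0$ by \eqref{E:leibniz}, because $\theta$ is injective on $X$.

It remains to rule out the case in which the form is symmetric. As $B$ is simple, $\End(B)\otimes\QQ$ is a division algebra. So $\gamma-1$ is an isogeny for each $\gamma\neq1$ in $\Gamma_0$, and no such $\gamma$ fixes a nonzero vector of $X$. Moreover the subalgebra spanned by $\Gamma_0$ is a division algebra. It is the simple factor of $\QQ[\Gamma_0]$ attached to $X$, so the Schur index of $X$ equals $\dim X$. The character of $X$ is real valued. By the Brauer--Speiser theorem \cite{Fein}, such a character has Schur index at most two. Thus $\dim X\leq2$.

If $\dim X=2$, then $\Gamma_0$ is an irreducible subgroup of $O_2$. It is not contained in the abelian group $SO_2$, so it contains a reflection, which fixes a nonzero vector. This is impossible. If $\dim X=1$, then $\Gamma_0$ has order at most two. The only involution in a division algebra is $-1$, so $\Gamma_0\subset\{\pm1\}$. Then $X$ has multiplicity $g\geq2$ in $\Omega_B$, again a contradiction.
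\end{proof}

\section{A criterion for geometric triviality}

\subsection{Cupping with Kodaira--Spencer}
For nonconstant $\tau\in K$, let $E_\tau$ be the curve $v^2=u(u-1)(u-\tau)$. The $u$-coordinate of a generic point of $E_\tau^\sharp$ is a generic solution of \emph{Picard's equation}
\begin{equation}\label{E:picard}
u''=\frac12\Big(\frac1u+\frac1{u-1}+\frac1{u-\tau}\Big)(u')^2-\Big(\frac1\tau+\frac1{\tau-1}+\frac1{u-\tau}\Big)u'+\frac{u(u-1)}{2\tau(\tau-1)(u-\tau)},
\end{equation}
where the prime denotes $\delta(\tau)^{-1}\delta$; see \cite{Manin}. Its generic type is minimal, is not geometrically trivial, and lives on a rational surface.

\begin{theorem}\label{T:main}
Let $p=\tp(a/K)$ be a minimal type of order $n$ living on a smooth projective variety $V$.
\begin{enumerate}
\item If $n\geq3$ and $\kappa_V$ vanishes on $H^0(V,\Omega^2)$, then $p$ is geometrically trivial.
\item Suppose that $n=2$ and $\kappa_V$ vanishes on $H^0(V,\Omega^1)$. Then $p$ fails to be geometrically trivial if and only if, after extending the base, $K\langle a\rangle$ contains a generic solution of \eqref{E:picard} for some nonconstant $\tau\in K$.
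\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $p$ is not geometrically trivial, and apply Proposition~\ref{P:quotient}. If $n\geq3$ then $\dim B\geq2$. Lemmas~\ref{L:twoform} and~\ref{L:descend} show that $\kappa_V$ is nonzero on two-forms. This proves (1).

If $n=2$, then $B$ is an elliptic curve with nonconstant $j$-invariant, so $\Gamma_0\subset\{\pm1\}$. If $\Gamma_0$ were trivial, Lemma~\ref{L:descend} would show that $\kappa_V$ is nonzero on one-forms. So $\Gamma_0=\{\pm1\}$.

Let $B'$ be the quotient of $B$ by the finite group of those $\alpha_\sigma$ which are translations. The remaining $\alpha_\sigma$ all induce the same involution $y\mapsto c-y$ of $B'$. Let $b'$ be the image of $b$ minus a half of $c$. Then $\sigma(b')=\pm b'$ for all $\sigma\in\Gamma$, and both signs occur. Now $b'$ lies in a $K$-definable coset of $(B')^\sharp$, and so does its conjugate $-b'$. Hence $2b'\in(B')^\sharp$. Since $(B')^\sharp$ is divisible and contains the torsion, $b'\in(B')^\sharp$.

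Write $B'=E_\tau$. The $u$-coordinate of $b'$ is fixed by $\Gamma$, so it lies in $K\langle a\rangle$, and it is a generic solution of \eqref{E:picard}. Conversely, if $K\langle a\rangle$ contains such a solution, then $p$ is nonorthogonal to $E_\tau^\sharp$ and is not geometrically trivial.
\end{proof}

\begin{cor}\label{C:main}
A minimal type of order $n\geq3$ over any $K$ is geometrically trivial if it lives on
\begin{enumerate}
\item a variety defined over the constants,
\item a rationally connected variety, or
\item a smooth complete intersection in projective space.
\end{enumerate}
In order two, the only exceptions are those in Theorem~\ref{T:main}(2). In particular this applies to the generic type, whenever it is minimal, of a system $\delta y_i=f_i(y_1,\dots,y_n)$ or an equation $\delta^ny=f(y,\dots,\delta^{n-1}y)$ with right-hand sides rational over $K$.
\end{cor}

\begin{proof}
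In case (1) there is a smooth projective model over the constants, and its Kodaira--Spencer class is zero. In case (2) a smooth projective model has no nonzero global forms of positive degree. In case (3) it has none of degree $0<i<n$, by the Lefschetz hyperplane theorem. The generic types in the last sentence live on $\mathbb P^n$.
\end{proof}

Case (3) covers implicit equations $F(y,\dots,\delta^ny)=0$ whose hypersurface has smooth projective closure. For example, the strongly minimal generic equations of DeVilbiss and Freitag \cite{DeVF} are geometrically trivial when $n\geq3$. We do not address the finer question of which relations hold between two solutions.

\subsection{Invariant hypersurfaces and ramification}
Picard's equation has invariant lines $u=0$, $u=1$ and $u=\tau$, and the last is not defined over the constants. We show that some such moving invariant curve is present in every exceptional case.

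\begin{lemma}\label{L:unramified}
Let $V$, $\delta$ and $Z$ be as in Definition~\ref{D:invariant}, with $Z$ not invariant. Let $A$ be an abelian variety over $K$, and let $b\in A^\sharp$ be algebraic over $K(V)$. Then $K(V)(b)$ is unramified over $Z$.
\end{lemma}

\begin{proof}
Let $M$ be the Galois closure of $K(V)(b)$ over $K(V)$. Let $\nu$ be a valuation of $M$ above $Z$, with ring $\OO_\nu$ and maximal ideal $\mathfrak m_\nu$. The derivation $\partial=x^{m+1}\delta$ maps $\OO_{V,Z}$ into its maximal ideal, and $\partial x/x$ is a unit. Both properties persist under unramified extension and under extraction of a root of $x$. Hence
\begin{equation}\label{E:log}
\partial(\OO_\nu)\subset\mathfrak m_\nu,\qquad\text{and}\qquad \nu(\partial h)=\nu(h)\ \text{ whenever }\ \nu(h)\neq0 .
\end{equation}

By Fact~\ref{F:dgroup}, $b$ has a unique lift $\tilde b\in G(M)$ with $\ld(\tilde b)=0$. We claim that $\tilde b\in G(\OO_\nu)$. By properness $b\in A(\OO_\nu)$, so we can write $\tilde b=y+w$ with $y\in G(\OO_\nu)$ and $w\in G_0(M)$. By \eqref{E:log}, the coordinates of $x^{m+1}\ld(y)$ lie in $\mathfrak m_\nu$. On the vector group $G_0$ we have $\ld(w)=\delta w-Cw$ for a $K$-linear map $C\colon G_0\to\Lie G$. If some coordinate of $w$ had negative valuation, then by \eqref{E:log} so would some coordinate of $x^{m+1}\ld(w)$. This contradicts $\ld(w)=-\ld(y)$, and the claim follows.

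Let $R\subset\OO_\nu$ be the image under $\tilde b$ of the local ring of $G$ at the reduction of $\tilde b$. Since $\delta\tilde b=s(\tilde b)$ and $s$ is regular, $\delta R\subset R$. Let $\sigma$ be in the inertia group of $\nu$, and suppose that $\sigma$ does not fix $R$ pointwise. Choose $r\in R$ such that $h=\sigma r-r$ has least possible valuation. Then $\nu(h)>0$. Since $\delta h=\sigma(\delta r)-\delta r$, we get $\nu(\delta h)\geq\nu(h)$, and so $\nu(\partial h)>\nu(h)$. This contradicts \eqref{E:log}. Thus inertia fixes $\tilde b$, and hence $b$.
\end{proof}

\begin{theorem}\label{T:hypersurfaces}
Let $p$ be a minimal type of order $n\geq2$ living on a smooth variety $V$, not necessarily complete, which is defined over the constants. If $V$ contains no invariant hypersurface over $K$, then $p$ is geometrically trivial. In particular, every strongly minimal system $\delta y_i=P_i(y_1,\dots,y_n)$ with $P_i\in K[y_1,\dots,y_n]$ and $n\geq2$ is geometrically trivial.
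\end{theorem}

\begin{proof}
No invariant hypersurface appears when we extend the base. Indeed, $\delta$ has no pole along a hypersurface which is not defined over $K$. If such a hypersurface were invariant, its generic type would be a forking extension of $p$ of order $n-1>0$.

Suppose that $p$ is not geometrically trivial. After extending the base, a generic point $b$ of some $A^\sharp$ is algebraic over $K(V)$, with $A$ simple and nonisotrivial. By Lemma~\ref{L:unramified} and purity of the branch locus, $K(V)(b)$ is the function field of a finite \'etale cover of $V$. In characteristic zero, such covers are defined over the constants along with $V$. So $K(V)(b)$ has a smooth projective model $V'$ with $\kappa_{V'}=0$. The point $b$ gives a surjection $V'\to A$. It follows that $\theta_A=0$, a contradiction.

For the last statement take $V=\mathbb A^n$. An invariant hypersurface would cut out an infinite and coinfinite definable set of solutions.
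\end{proof}

\section{Manin kernels over fields of classical functions}

From now on $K$ contains $\CC$ and $\delta$ is $\CC$-linear. By \eqref{E:order}, finding the order of $A^\sharp$ amounts to finding $U(A)$. We will show that for many fields $U(A)$ is flat in every direction, and not just along $\delta$. Hodge theory then controls its dimension.

\subsection{Flat subbundles of the Hodge bundle}
Let $\mathcal A\to S$ be an abelian scheme of relative dimension $g$ over a smooth connected complex variety. Let $\HH$ be the local system of first cohomology with complex coefficients, and let $\Omega$ be the Hodge subbundle. Let $N$ be the identity component of the Zariski closure of the monodromy group.

\begin{fact}[{Deligne, \cite[\S4.2]{Deligne71}, \cite[Prop.~1.13]{Deligne87}}]\label{F:deligne}
The group $N$ is semisimple. On a finite \'etale cover of $S$ where the monodromy lies in $N$, there is a decomposition of complex variations of Hodge structure $\HH=\bigoplus_i\LL_i\otimes M_i$. The $\LL_i$ are polarizable and are pairwise nonisomorphic irreducible local systems. The $M_i$ are constant complex Hodge structures.
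\end{fact}

Since $\HH$ has only the types $(1,0)$ and $(0,1)$, there are two possibilities for each $i$. Either $\LL_i$ has both types and $M_i$ has one, or $\LL_i$ has a single type. In the second case $\LL_i$ is unitary; we give it type $(0,0)$, so that $M_i=M_i^{1,0}\oplus M_i^{0,1}$. Let $\HH^u$ be the sum of the $\LL_i\otimes M_i^{1,0}$ over the indices of the second kind.

\begin{lemma}\label{L:hodge}
\begin{enumerate}
\item For every $s\in S$, the space $\HH^u_s$ is the largest $N$-stable subspace of $\Omega_s$. In particular $\HH^u$ is a flat subbundle of $\Omega$, defined on $S$ itself.
\item Suppose that the geometric generic fiber is simple and does not descend to $\CC$. Then all the $\LL_i$ have the same rank $d\geq2$. If $\HH^u\neq0$, then $d$ divides $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $N$-stable subspace has the form $\bigoplus\LL_{i,s}\otimes M_i'$ with $M_i'\subset M_i$. It lies in $\Omega_s$ exactly when $M_i'=0$ for indices of the first kind and $M_i'\subset M_i^{1,0}$ for those of the second. This proves (1).

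The sum of the $\LL_i\otimes M_i$ over an $\Aut(\CC)$-orbit of indices is a rational subvariation, and it defines an abelian subvariety of the geometric generic fiber. By simplicity there is one orbit. So the $\LL_i$ have a common rank $d$ and a common multiplicity $\mu$, and $2g=kd\mu$, where $k$ is the number of indices. If $d=1$, the connected semisimple group $N$ is trivial, and the family is isotrivial. Hence $d\geq2$.

Suppose that $\HH^u\neq0$, and let $\LL_1$ be of the second kind. If $\LL_1$ is not self-dual, then none of its conjugates is. As $\HH$ is self-dual, the indices come in pairs, and $k$ is even. If $\LL_1$ is self-dual, then being unitary it is isomorphic to its complex conjugate. Complex conjugation then exchanges $\LL_1\otimes M_1^{1,0}$ and $\LL_1\otimes M_1^{0,1}$, so $\mu$ is even. In both cases $d$ divides $g$.
\end{proof}

\subsection{Tame fields}

\begin{definition}\label{D:tame}
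Let $F$ be an algebraically closed differential field. A differential field extension $F\subset F(V)$ is a \emph{tame step} if $V$ is a connected algebraic group over $F$ containing no invariant hypersurface. We do not require $\delta$ to be regular on $V$, or to respect the group law. A field $K$ is \emph{tame} if each of its finitely generated differential subfields embeds over $\CC$ in the last term of a tower
\[
\CC=F_0\subset F_1\subset\dots\subset F_r,\qquad F_{i+1}=F_i(V_i)^{\alg},
\]
in which every $F_i\subset F_i(V_i)$ is a tame step.
\end{definition}

\begin{example}
The extension $\CC\subset\CC(t)$ with $\delta t=1$ is a tame step. So is every strongly normal extension of $F$. By \cite[Ch.~VI]{Kolchin} such an extension is the function field of a connected algebraic group, generated by a solution of a logarithmic differential equation. All solutions in the differential closure of $F$ are translates of one another by constant points. They are therefore all generic, and no hypersurface is invariant.

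It follows that Picard--Vessiot and Liouvillian towers over $\CC(t)$ are tame, as is the field of classical functions in the sense of Umemura \cite{Umemura}. Taking $V=\mathbb A^n$, we may also adjoin a generic solution of any strongly minimal polynomial system with $n\geq2$, such as the first Painlev\'e equation.
\end{example}

\begin{theorem}\label{T:flat}
Let $K$ be tame, or of transcendence degree one over $\CC$ with $\delta\neq0$. For every abelian variety $A$ over $K$, the space $U(A)$ is stable under $\nabla_\partial$ for all $\partial\in\Der_\CC(K)$.
\end{theorem}

\begin{proof}
In transcendence degree one, $\delta$ spans $\Der_\CC(K)$ and there is nothing to prove. The conclusion passes to differential subfields, and it holds for $\CC$. So assume that it holds for an algebraically closed $F$ of finite transcendence degree over $\CC$, and let $L=F(V)$ be a tame step. We prove it for $L^{\alg}$.

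An abelian variety over a finite extension of $L$ is geometrically a direct factor of its Weil restriction to $L$. So we may assume that $A$ is defined over $L$. Put $U=U(A)$.

\smallskip
\emph{Step 1: $U$ is stable under $\Der_F(L)$.}
Choose a smooth complex variety $T$ whose function field is a differential subfield of $F$ with algebraic closure $F$, and over which our data are defined. After shrinking $T$, the group $V$ spreads out to a smooth group scheme $\mathcal V\to T$ with connected fibers. Choose a dense open $S\subset\mathcal V$ on which $A$ extends to an abelian scheme, $\delta$ is a regular vector field, and $U$ extends to a subbundle of $\Omega$. We may assume that every component of $\mathcal V\setminus S$ dominates $T$.

Fix a general $t_0\in T$, a base point in the fiber $S_{t_0}$, and let $H$ be the fiber of $\HH$ there. Parallel transport of $U$ gives a holomorphic map $W$ from the universal cover $\widetilde S$ to a Grassmannian of $H$. It is equivariant for the monodromy, and it is constant along the integral curves of $\delta$. Let
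\[
J=\{\gamma\in GL(H):\gamma W(s)=W(s)\text{ for all }s\in\widetilde S\}.
\]
This is an algebraic subgroup normalized by the monodromy group of $S$.

We claim that the monodromy around each divisorial component $Z$ of $\mathcal V\setminus S$ lies in $J$. Since $Z$ is not invariant, near a general point of $Z$ there are analytic coordinates $(x,z)$ in which $Z=\{x=0\}$ and $\delta$ is a multiple of $\partial/\partial x$. There $W$ does not depend on $x$. So the monodromy $\gamma$ of a small loop in the $x$-coordinate satisfies $\gamma W(s)=W(s)$ on a nonempty open subset of $\widetilde S$. By analytic continuation this holds everywhere, which proves the claim.

The kernel of $\pi_1(S_{t_0})\to\pi_1(\mathcal V_{t_0})$ is normally generated by such loops. The group $\pi_1(\mathcal V_{t_0})$ is abelian, because $\mathcal V_{t_0}$ is a connected Lie group. Hence $J$ contains the commutator subgroup of the monodromy group of $S_{t_0}$. Let $N$ be the group of Fact~\ref{F:deligne} for the family over $S_{t_0}$. It is connected and semisimple, hence perfect, and therefore $N\subset J$.

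Thus $U_s$ is an $N$-stable subspace of $\Omega_s$ for every $s\in S_{t_0}$. By Lemma~\ref{L:hodge}(1), the restriction of $U$ to $S_{t_0}$ lies in a flat subbundle of $\Omega$. As $t_0$ is general, the smallest $\Der_F(L)$-stable subspace $U'$ containing $U$ lies in $\Omega_A$. The connection is integrable and $[\delta,\Der_F(L)]\subset\Der_F(L)$, so $U'$ is also $\nabla_\delta$-stable. By maximality $U'=U$.

\smallskip
\emph{Step 2: $U$ is stable under $\Der_\CC(L)$.}
Extend a basis of $\Der_\CC(F)$ to derivations $\partial_1,\dots,\partial_k$ of $L$. Put $U^{(0)}=U$ and $U^{(j+1)}=U^{(j)}+\sum_i\nabla_{\partial_i}U^{(j)}$. By Step~1 and integrability, each $U^{(j)}$ is stable under $\Der_F(L)$. The chain stops at a subspace $\widetilde U$ stable under all of $\Der_\CC(L)$.

Let $v\in V(F)$ be a point of the dense open set where all these data are regular, the $U^{(j)}$ are subbundles, and their defining relations hold fiberwise. Subtracting suitable $F$-derivations, we can make $\delta$ and the $\partial_i$ preserve the maximal ideal of $v$. This changes neither the stability of $U$ nor the spaces $U^{(j)}$. The modified derivations induce the Gauss--Manin connection of the fiber $A_v$ over $F$.

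Hence $U_v$ is $\nabla_\delta$-stable, so $U_v\subset U(A_v)$. Also $\widetilde U_v$ is spanned by iterated derivatives of elements of $U_v$. By our assumption on $F$, these derivatives stay in $U(A_v)\subset\Omega_{A_v}$. Such points $v$ are Zariski dense, so $\widetilde U\subset\Omega_A$. Since $\widetilde U$ is $\nabla_\delta$-stable, $\widetilde U=U$.
\end{proof}

\subsection{The possible orders}

\begin{theorem}\label{T:orders}
Let $K$ be as in Theorem~\ref{T:flat}, and let $A$ be a simple nonisotrivial abelian variety of dimension $g$ over $K$. Then $n=\ord A^\sharp$ satisfies
\begin{equation}\label{E:pairs}
n=2g,\qquad\text{or}\qquad g<n<2g\ \text{ and }\ \gcd(g,n)>1 .
\end{equation}
Conversely, every pair $(g,n)$ satisfying \eqref{E:pairs} occurs over $\CC(t)^{\alg}$.
\end{theorem}

\begin{proof}
Spread $A$ out over a complex variety $S$. By Theorem~\ref{T:flat}, $U(A)$ is a sub-local system of $\HH$ contained in $\Omega$, and so it lies in $\HH^u$. Its rank is a multiple of the integer $d\geq2$ of Lemma~\ref{L:hodge}(2). If $n<2g$, then $U(A)\neq0$, so $d$ divides $g$. Then $d$ also divides $n=2g-\dim U(A)$.

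For the converse, recall that a general curve section of a smooth quasiprojective variety surjects onto its fundamental group. The function field of such a curve embeds in $\CC(t)^{\alg}$. For $n=2g$, take a curve section of the moduli space of principally polarized abelian varieties with a level structure. Then $\HH$ is irreducible under $N=Sp_{2g}$, so $A$ is simple and $U(A)=0$.

Otherwise write $g=em$ and $2g-n=jm$, with $m\geq2$ and $1\leq j<e$. Let $E$ be a CM field of degree $2e$. Choose a Hermitian form on $E^m$ which is definite at $j$ archimedean places and has signature $(m-1,1)$ at the other $e-j$. Shimura's construction \cite{Shimura}, \cite[\S9.6]{BL} gives an abelian scheme of dimension $g$ with multiplication by an order of $E$. Its base is the quotient of a product of $e-j$ balls by an arithmetic subgroup of the special unitary group, and this subgroup is the monodromy group. Restrict the family to a general curve section.

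By Borel's density theorem, $N$ is a product of $e$ copies of $SL_m$. We have $\HH=\bigoplus_{\sigma\colon E\to\CC}\HH_\sigma$, where $N$ acts on $\HH_\sigma$ through the standard representation of one factor or its dual. At an indefinite place both eigenspaces have two Hodge types. At a definite place one eigenspace lies in $\Omega$ and the other has type $(0,1)$. So $\HH^u$ is a sum of $j$ eigenspaces. These are algebraic subbundles, whence $U(A)=\HH^u$ and $\ord A^\sharp=2g-jm=n$.

Finally, $A$ is simple because the rational cohomology is irreducible under $N$. For $m\geq3$, the $\HH_\sigma$ are pairwise nonisomorphic and are permuted transitively by $\Aut(\CC)$. For $m=2$, a proper nonzero rational subrepresentation would contain the standard representation of each factor exactly once. At a definite place this would give a real form of the standard representation of $SU(2)$, and there is none.
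\end{proof}

\begin{cor}\label{C:prime}
Let $K$ be a tame field containing $\CC(t)$. The orders of the nontrivial locally modular minimal types over $K$ are exactly $2$ and the composite numbers. In particular every strongly minimal set of odd prime order over $K$ is geometrically trivial.
\end{cor}

\begin{proof}
By Fact~\ref{F:trichotomy}, these are the numbers $n$ appearing in \eqref{E:pairs}. Every even number appears as $2g$. If an odd $n$ appears, then $\gcd(g,n)$ is a proper divisor of $n$ greater than one. If $n=mk$ with $m,k\geq3$ odd, take $g=m(k+1)/2$.
\end{proof}

\begin{remark}\label{R:correction}
Since $U(A)\subset\ker\theta_A$, we always have $\ord A^\sharp\geq g+\rk\theta_A$. In \cite[\S6.3]{DF} this is stated as an equality, but equality holds only when $\ker\theta_A$ is $\nabla_\delta$-stable. The two ranks are distinguished in \cite{Andre}. For instance, a simple nonisotrivial Jacobian of a Picard curve over $\CC(t)^{\alg}$ has $g=3$ and $\rk\theta_A\leq2$, as shown in \cite{DF}. Its Manin kernel has order $6$ by Theorem~\ref{T:orders}. More generally, over a tame field no simple abelian variety of prime dimension has a Manin kernel of order strictly between $g$ and $2g$.
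\end{remark}

\section{Applications to moduli of abelian varieties}

\subsection{Hilbert modular varieties}
We now show that Theorem~\ref{T:orders} fails without a hypothesis on the field. This gives a constructive form of the existence result announced in \cite[\S1.1]{DF}.

\begin{theorem}\label{T:hilbert}
Let $g<n\leq2g$. There is a differential field, finitely generated of transcendence degree $2g-n+1$ over $\CC$, carrying a geometrically simple nonisotrivial abelian variety of dimension $g$ whose Manin kernel has order $n$. In particular every odd order $n\geq3$ occurs over a field $\CC(t,y)$, where $y$ solves a first order equation over $\CC(t)$. For odd prime $n$, transcendence degree two is the least possible.
\end{theorem}

\begin{proof}
Put $r=2g-n$. Let $X$ be a Hilbert modular variety, with level structure, for a totally real field of degree $g$. The real multiplication splits the de Rham bundle of the universal family as $\bigoplus_{i=1}^gH_i$, with $H_i$ flat of rank two. It splits the Hodge bundle into lines $\omega_i\subset H_i$. The Kodaira--Spencer map is an isomorphism $T_X\cong\bigoplus_iT_i$, where $T_i=\Hom(\omega_i,H_i/\omega_i)$.

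Choose $s\in X$ with simple fiber. Choose a smooth subvariety $S$ of dimension $r+1$ through $s$, with general tangent space at $s$. The geometric generic fiber $A$ over $S$ is simple, since endomorphisms specialize injectively. At $s$, and hence at the generic point of $S$, the tangent space of $S$ meets $\bigoplus_{i>r}T_i$ in a line with nonzero projection to every $T_i$ with $i>r$. Let $\delta$ be a rational vector field on $S$ spanning this line.

Then $\omega_i$ is $\nabla_\delta$-stable exactly when $i\leq r$. The space $U(A)$ is stable under the real multiplication, so it is a sum of some of the $\omega_i$, each of them $\nabla_\delta$-stable. Thus $\dim U(A)=r<g$. So $A$ is nonisotrivial and $\ord A^\sharp=n$.

For odd $n$, take $g=(n+1)/2$, so that $S$ is a surface. Choose $t\in\CC(S)$ with $\delta t\neq0$ and rescale $\delta$ so that $\delta t=1$. Then $\CC(S)$ is generated over $\CC(t)$ by a solution of a first order equation; it suffices to take a transcendental element generating it as a differential field, or to adjoin one algebraic element. The last assertion follows from Theorem~\ref{T:orders}.
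\end{proof}

\subsection{The Kodaira--Spencer stratification and the Torelli locus}
In \cite[\S6.5]{DF} it is asked whether every Kodaira--Spencer rank $1\leq j\leq g$ is attained by a simple abelian variety, and whether it is attained by a Jacobian. Both answers are positive, and classical Schiffer variations give a single example for both.

\begin{proposition}\label{P:jacobians}
For $g\geq2$ and $1\leq j\leq g$, there is a curve of genus $g$ over a differential field whose Jacobian is simple and has Kodaira--Spencer rank $j$.
\end{proposition}

\begin{proof}
Let $K$ be the algebraic closure of the function field of the moduli space of curves of genus $g$, and let $C$ be the generic curve. Its Jacobian is simple. The Kodaira--Spencer map identifies $\Der_\CC(K)$ with $H^1(C,T_C)$, which is dual to $H^0(C,(\Omega^1)^{\otimes2})$.

Choose general points $p_1,\dots,p_j\in C(K)$ and trivialize the cotangent lines at these points. Let $\delta$ correspond to the functional $q\mapsto\sum_iq(p_i)$. By Serre duality, cup product with $\KS_C(\delta)$ is the bilinear form $(\omega,\omega')\mapsto\sum_i\omega(p_i)\omega'(p_i)$ on $H^0(C,\Omega^1)$. The $j$ evaluation functionals are linearly independent, so this form has rank $j$. The Abel--Jacobi map identifies it with $\theta$ for the Jacobian.
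\end{proof}

\end{document}
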